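\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Rho}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\intprod}{\;\rule{5pt}{.3pt}\rule{.3pt}{7pt}\;}
\begin{document}
\title[Metric connections and Anosov flows]{Metric Connections and Anosov Flows
in Projective Differential Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give global criteria for a projective structure with Anosov geodesic flow to
come from a Riemannian metric. On a closed surface, a volume-preserving
torsion-free connection with such a flow is projectively equivalent to a
Levi-Civita connection if and only if it is geodesically complete, and it is
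enough to test the closed geodesics. On a closed manifold of any dimension, an
Anosov projective structure comes from a Riemannian metric as soon as it comes
from a Finsler metric. In particular, closed Douglas manifolds of negative flag
curvature are Randers. The proof for surfaces extends a first integral
holomorphically across a twistor space. In higher dimensions we reduce to a
version of Banach's problem on isometric hyperplanes.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $M$ is a smooth connected oriented manifold of dimension $n\geq2$.
A projective structure on $M$ is a class of torsion-free connections that share
their unparameterised geodesics. It is called metrisable if it contains the
Levi-Civita connection of a Riemannian metric. We shall show that, when the
geodesic flow is Anosov, metrisability is governed by global properties of this
flow. On a surface, it can be read off from the closed geodesics.

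Building on work of Sinjukov and Mike\v{s}, Eastwood and Matveev~\cite{em}
expressed metrisability as a projectively invariant linear system of finite
type. Local obstructions have since been extracted from this
system~\cite{bde,de}. On closed manifolds, the problem has been approached
through pseudo-holomorphic curves~\cite{m1} and the calculus of
variations~\cite{m2}. Our criteria are dynamical, and some notation is required
before they can be stated.

We use abstract indices and the curvature conventions of~\cite{em}. A
torsion-free connection is called special if it preserves a volume
form~$\epsilon$. A projective class contains one such connection for each
choice of~$\epsilon$, and $\nabla$ will always be special. We write $y^a$ and
$\xi_a$ for the fibre variables on $TM$ and $T^*M$. Functions on these bundles
are defined away from the zero section, and homogeneous means positively
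homogeneous in the fibre variable. On such functions $\nabla_a$ denotes the
horizontal derivative. It annihilates $y^b$ and $\xi_b$ and commutes with
$\partial_b=\partial/\partial y^b$. The geodesic spray is
$$X=y^a\nabla_a.$$

Let $SM$ be the bundle of oriented directions. If $\rho$ is a smooth positive
function on~$TM$, homogeneous of degree one, then $X/\rho$ descends to $SM$ and
generates the geodesic flow. Other choices of $\rho$, or of $\nabla$ in its
projective class, merely change the time. Hence, for closed~$M$, the Anosov
property depends only on the projective structure. It is an open condition. It
holds for negatively curved metrics and for convex projective surfaces of genus
at least two~\cite{b}. After one circuit of a closed geodesic of~$\nabla$, the
affinely parameterised velocity is multiplied by a positive number, which we
call the multiplier of that geodesic.

\begin{proposition}\label{key}
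The projective structure of $\nabla$ is metrisable if and only if there is a
positive definite symmetric tensor $\sigma^{bc}$ such that
\begin{equation}\label{hyperplanes}
v^a\xi_b\xi_c\nabla_a\sigma^{bc}=0\quad\mbox{whenever }v^a\xi_a=0.
\end{equation}
\end{proposition}
\begin{proof}
The condition says that the left-hand side, as a polynomial in $v$ and~$\xi$,
is divisible by~$v^a\xi_a$. Equivalently,
$\nabla_a\sigma^{bc}=\delta_a{}^b\mu^c+\delta_a{}^c\mu^b$ for some~$\mu^a$. By
\cite[Theorems 2.2 and 2.3]{em}, this equation has a positive definite solution
precisely when the projective structure is metrisable.
\end{proof}

\begin{proposition}\label{volume}
The geodesic flow preserves a smooth volume form on $SM$ if and only if there
is a smooth function $u$ on $TM$ such that
\begin{equation}\label{integral}
u>0,\quad u\mbox{ is even and homogeneous of degree two},\quad Xu=0.
\end{equation}
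\end{proposition}
\begin{proof}
Since $\nabla$ is special, $X$ preserves the volume form $\Omega$ that
$\epsilon$ induces on~$TM$. Let $Y=y^a\partial_a$. The volume forms on $SM$
pull back to the forms $\pm fY\intprod\Omega$ with $f>0$ homogeneous of
degree~$-n$. As $X/\rho$ commutes with~$Y$, the Lie derivative of
$fY\intprod\Omega$ along $X/\rho$ is $X(f/\rho)\,Y\intprod\Omega$. Therefore,
invariant volume forms correspond to positive solutions
$u=(f/\rho)^{-2/(n+1)}$ of $Xu=0$. Finally, we may replace $u(y)$ by
$u(y)+u(-y)$.
\end{proof}

A Finsler metric is a smooth positive function $F$ on~$TM$, homogeneous of
degree one, for which $\partial_a\partial_bF$ is positive definite on
$T_xM/\R y$. It need not be even. We call $F$ compatible with $\nabla$ if the
two have the same oriented unparameterised geodesics. If there is such an~$F$,
the projective structure is called Finsler metrisable. Our results are as
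follows.

\begin{theorem}\label{surfaces}
Suppose $\nabla$ is a special connection on a closed surface and that its
geodesic flow is Anosov. The following are equivalent.
\begin{enumerate}
\item The projective structure is metrisable.
\item The projective structure is Finsler metrisable.
\item The geodesic flow preserves a smooth volume form.
\item The connection $\nabla$ is geodesically complete.
\item Every closed geodesic has multiplier one.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{finsler}
Suppose that $M$ is closed with Anosov geodesic flow, or that $n\geq3$ and the
geodesic flow has a dense orbit in~$SM$. If the projective structure is Finsler
metrisable, then it is metrisable by a Riemannian metric~$g$, unique up to a
constant factor. The compatible Finsler metrics are exactly
\begin{equation}\label{randers}
F=c\sqrt{g_{ab}y^ay^b}+\beta_ay^a,\qquad
c\in\R,\quad d\beta=0,\quad|\beta|_g<c.
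\end{equation}
\end{theorem}

A Finsler metric that is compatible with some connection is known as a Douglas
metric.
\begin{corollary}\label{douglas}
A Douglas metric of negative flag curvature on a closed manifold has the Randers
form~{\rm(\ref{randers})}. If it is reversible, then it is Riemannian.
\end{corollary}

Theorem~\ref{surfaces} has no local counterpart. Every projective surface is
locally Finsler metrisable~\cite{ab}, whereas a generic one is nowhere
metrisable~\cite{bde}. To our knowledge, the implication from (3) to (1) was
previously known only for particular families. These are the convex flat
projective structures, treated by Benoist~\cite{b}, the Weyl connections,
treated by Dairbekov and Paternain~\cite{dp}, and certain connections built
from holomorphic differentials, treated by Mettler and Paternain~\cite{mp}. Its
linearisation at a metric is a case of the injectivity of the X-ray transform
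on symmetric $3$-tensors, due for Anosov surfaces to Guillarmou~\cite{gu}. The
closest relatives of Theorem~\ref{finsler} known to us are Szab\'o's
metrisation of Berwald spaces~\cite{sz} and the theorem of Mo and
Shen~\cite{ms}, which reaches the Randers form for $n\geq3$ from negative
scalar flag curvature in place of the Douglas condition.

\section{Finsler metrics}
The Euler--Lagrange equation of $F$ does not depend on the parameterisation.
Since $\nabla$ is torsion-free, $F$ is therefore compatible with $\nabla$ if
and only if $X\partial_bF=\nabla_bF$. Applying $\partial_a$ and separating the
skew and symmetric parts, we obtain
\begin{equation}\label{hamel}
\nabla_a\partial_bF=\nabla_b\partial_aF\quad\mbox{and}\quad
X\partial_a\partial_bF=0.
\end{equation}
Conversely, contracting the first equation with $y^a$ returns the
Euler--Lagrange equation. These are the classical equations of Hamel and
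Rapcs\'ak. They are linear, and they are preserved under $y\mapsto-y$.

The last part of Theorem~\ref{finsler} is now easy. For Riemannian~$F$, the use
of first integrals to prove such uniqueness goes back to Matveev and
Topalov~\cite{mt}.

\begin{proposition}\label{unique}
Suppose the geodesic flow has a dense orbit and the projective structure is
metrisable by~$g$. Then the compatible Finsler metrics are given
by~{\rm(\ref{randers})}. In particular, $g$ is unique up to a constant factor.
\end{proposition}
\begin{proof}
Let $F$ be compatible. The vertical Hessians of $F$ and of $|y|_g$ are inner
products on $T_xM/\R y$. By~(\ref{hamel}), both are parallel along geodesics.
The trace of the first with respect to the second is thus a continuous
invariant function on~$SM$, and so it is a constant, say $(n-1)c$. On the unit
sphere in~$T_xM$, this trace is the spherical Laplacian of $F$ plus $(n-1)F$.
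Hence $F-c$ is a spherical harmonic of degree one, which is to say that
$F=c|y|_g+\beta_ay^a$. The first equation of (\ref{hamel}) now reads
$d\beta=0$, and positivity of $F$ means that $|\beta|_g<c$. Conversely,
(\ref{randers}) is a Finsler metric satisfying~(\ref{hamel}).
\end{proof}

\section{Hyperplane sections}
In this section $n\geq3$. We shall represent a compatible Finsler metric by a
function on $T^*M$ whose restrictions to hyperplanes are carried linearly along
geodesics. A dense geodesic makes all these restrictions equivalent, and this
is the situation of Banach's problem on isometric subspaces.

We begin with the form of Banach's problem that we need. The argument for odd
$n$ is Gromov's~\cite{gr}. The degree argument for even $n$ is one that we
recall from recent work of Lu and Yang~\cite{ly}. We give both in full, since
our function is not assumed to be convex or even positive.

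\begin{proposition}\label{banach}
Let $m$ be a smooth function on $\R^n\setminus\{0\}$, homogeneous of degree
$-n-1$, where $n\geq3$. Suppose each hyperplane $U\subset\R^n$ has an inner
product depending smoothly on~$U$. Suppose there is a function $m_0\not\equiv0$
such that, for every~$U$, some linear isometry $A:\R^{n-1}\to U$ satisfies
$m\circ A=m_0$. Then $m=\pm Q^{-(n+1)/2}$ for a positive definite quadratic
form~$Q$.
\end{proposition}
\begin{proof}
Let $G\subset{\mathrm{O}}(n-1)$ be the stabiliser of~$m_0$. Consider the pairs
$(z,A)$, where $z\in S^{n-1}$ and $A:\R^{n-1}\to z^\perp$ is an isometry with
$m\circ A=m_0$. They form a smooth principal $G$-bundle over~$S^{n-1}$. To see
this, truncate the expansion in spherical harmonics at a degree so high that
the truncation of $m_0$ still has stabiliser~$G$. Sending an arbitrary isometry
$A$ to the truncation of $m\circ A$ gives a smooth equivariant map from the
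frame bundle onto an orbit ${\mathrm{O}}(n-1)/G$, and our pairs form one of its
fibres. Thus $TS^{n-1}$ has a clutching map $\kappa:S^{n-2}\to G$.

It suffices to show that $m_0=\pm Q_0^{-(n+1)/2}$ with $Q_0$ a positive
definite quadratic form. For then $m$ has constant sign, and
$|m|^{-2/(n+1)}$ is quadratic on each hyperplane. Any two vectors lie in a
hyperplane, so this function obeys the parallelogram law.

Suppose $n$ is odd. If $m_0$ is not constant on the unit sphere, then $G$ is
not transitive there. For a unit vector~$e$, the map $z\mapsto\kappa(z)e$ from
$S^{n-2}$ to itself is then not surjective, so it is null-homotopic. This gives
a nowhere vanishing vector field on the even-dimensional sphere~$S^{n-1}$,
which is impossible. Hence $m_0$ is a multiple of $|e|^{-n-1}$.

Suppose $n$ is even. By Serre's theorem, the even-degree homotopy group
$\pi_{n-2}(G)$ is finite. Our bundle is therefore trivialised by pulling back
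along a smooth map $f:S^{n-1}\to S^{n-1}$ of some degree $d>0$. We obtain a
smooth family of linear isomorphisms
$$A(z):\R^{n-1}\to f(z)^\perp\quad\mbox{with }m\circ A(z)=m_0.$$
For $e\neq0$, the direction of $A(z)e$ is perpendicular to~$f(z)$. As a
function of $z$ it is thus homotopic to~$f$, has degree~$d$, and is surjective.
Choosing $e$ with $m_0(e)\neq0$, we see that $m$ never vanishes. Put
$N=|m|^{-1/(n+1)}$ and $N_0=|m_0|^{-1/(n+1)}$. For every $e\neq0$, the map
$A_e:z\mapsto A(z)e$ takes $S^{n-1}$ with degree $d$ onto the star-shaped
hypersurface $\{N=N_0(e)\}$. Let $\eta$ be the contraction of the volume form
on $\R^n$ with the position vector. For a homogeneous polynomial $p$ of
degree~$k$,
$$\int_{S^{n-1}}A_e^*(p\eta)=d\,N_0(e)^{n+k}\int_{\{N=1\}}p\eta.$$
The left-hand side is a polynomial in~$e$. Taking $p=1$ and $p=|\xi|^2$, we
find that $N_0^n$ and $N_0^{n+2}$ are polynomials. Thus $N_0^2$ is a rational
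function, a power of which is a polynomial. By unique factorisation it is
itself a polynomial, necessarily quadratic.
\end{proof}

Now let $F$ be a compatible Finsler metric. Replacing it by $F(y)+F(-y)$, we
may suppose that it is even. The volume form $\epsilon$ allows us to integrate
a function on $T_x^*M$, homogeneous of degree~$-n$, over the sphere of rays. We
denote this integral by~$\oint$. It commutes with~$\nabla_a$, because parallel
transport preserves~$\epsilon$.

We use two classical facts about the sphere~\cite{g}. The cosine transform is a
topological automorphism of the space of smooth even functions. An odd
continuous function whose integral over every hemisphere vanishes is zero. By
the first fact, we may follow Pogorelov's treatment of the flat case~\cite{p}
and write
$$F(x,y)=\oint|\xi_ay^a|\,m(x,\xi)$$
for a unique smooth even function $m$ on~$T^*M$, homogeneous of degree $-n-1$.
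The first equation of (\ref{hamel}) becomes
$$\oint\operatorname{sgn}(\xi_cy^c)\,(\xi_b\nabla_am-\xi_a\nabla_bm)=0
\quad\mbox{for all }y.$$
The bracket is odd in~$\xi$, so it vanishes by the second fact. In other words,
\begin{equation}\label{transport}
v^a\nabla_am=0\quad\mbox{whenever }v^a\xi_a=0.
\end{equation}

\begin{theorem}\label{higher}
Suppose $n\geq3$ and the geodesic flow has a dense orbit. If the projective
structure is Finsler metrisable, then it is metrisable.
\end{theorem}
\begin{proof}
For $y\neq0$, let $y^\perp\subset T_x^*M$ be its annihilator. Parallel
transport along a geodesic maps the annihilators of its velocity linearly onto
one another. By~(\ref{transport}), these maps preserve~$m$.

The restriction of $m$ to $y^\perp$ is not identically zero, because
$$\partial_a\partial_bF=2\oint\delta(\xi_cy^c)\,\xi_a\xi_b\,m.$$
The dual of $\partial_a\partial_bF$ is an inner product on~$y^\perp$. Rescale
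it so that $m^2$ has mean value one on its unit sphere. The result depends
smoothly on the line through~$y$. By (\ref{hamel}) and~(\ref{transport}), it is
preserved by parallel transport along geodesics.

Restricting $m$ to these unit spheres defines a continuous map from $SM$ to the
Hausdorff space $C^0(S^{n-2})/{\mathrm{O}}(n-1)$. This map is invariant under
the geodesic flow, so it is constant. Proposition~\ref{banach} therefore
applies in each cotangent space. Since $F>0$, it yields
$$m=(\sigma^{bc}\xi_b\xi_c)^{-(n+1)/2}$$
for a smooth positive definite tensor~$\sigma^{bc}$. Now (\ref{transport}) is
exactly~(\ref{hyperplanes}), and Proposition~\ref{key} completes the proof.
\end{proof}

\section{Stable and unstable directions}
In this section and the next two, $M$ is a closed surface and the geodesic flow
is Anosov. Ghys~\cite{gh} showed that an Anosov flow on a circle bundle over a
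closed surface is orbit equivalent to a finite cover of the geodesic flow of a
hyperbolic surface. In particular, our flow is transitive and $\chi(M)<0$. The
curvature of $\nabla$ is given by
\begin{equation}\label{curvature}
(\nabla_a\nabla_b-\nabla_b\nabla_a)v^c=
\delta_a{}^c\Rho_{bd}v^d-\delta_b{}^c\Rho_{ad}v^d,
\end{equation}
where $\Rho_{ab}$ is the Ricci tensor, which is symmetric. We write
$\Rho(v,w)$ for $\Rho_{ab}v^aw^b$.

\begin{proposition}\label{livsic}
If every closed geodesic has multiplier one, then {\rm(\ref{integral})} has a
solution.
\end{proposition}
\begin{proof}
The function $\rho^{-1}X\log\rho$ descends to~$SM$. Its integral around a
closed orbit of $X/\rho$ is the logarithm of the multiplier. By the smooth
Liv\v{s}ic theorem~\cite{lmm}, a smooth function with vanishing integrals
around the closed orbits of a transitive Anosov flow is the derivative of a
smooth function along the flow. Hence $X\log\rho=Xf$ for a smooth function $f$
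on~$SM$. Take $u=\rho^2e^{-2f}$ and symmetrise.
\end{proof}

From now on, fix a solution $u$ of~(\ref{integral}). Our aim is to show that it
is a quadratic form in~$y$. The Anosov property will enter through the
following substitute for negative curvature.

\begin{proposition}\label{riccati}
There is a smooth even function $\phi$ on~$TM$, homogeneous of degree zero,
such that
\begin{equation}\label{convex}
X^2\phi-(X\phi)^2-\Rho(y,y)>0.
\end{equation}
\end{proposition}
\begin{proof}
Identify $SM$ with $\Sigma=\{u=1\}$, to which $X$ is tangent. By the proof of
Proposition~\ref{volume}, the flow of $X$ on $\Sigma$ preserves a smooth
measure $\nu$ that is also invariant under $y\mapsto-y$. A tangent vector to
$\Sigma$ determines a Jacobi field~$J$. By~(\ref{curvature}), the function
$j=\epsilon(y,J)$ satisfies
$$j''+\Rho(y,y)j=0.$$
The pair $(j,j')$ identifies $T\Sigma/\R X$ with~$\R^2$, and the fibre
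direction is the line $j=0$. The stable and unstable bundles give two
everywhere distinct continuous invariant line fields in this quotient.

First we show that neither line is ever the fibre direction. The argument is a
classical one (cf.~\cite{dp}). Write either line as the span of
$(\sin\alpha,\cos\alpha)$, where $\alpha:\Sigma\to\R/\pi{\mathbb{Z}}$ is
continuous. Then
$$X\alpha=\cos^2\alpha+\Rho(y,y)\sin^2\alpha.$$
Along an orbit, a lift of $\alpha$ can therefore cross multiples of $\pi$ only
upwards. Since $\chi(M)\neq0$, every class in $H^1(\Sigma,\R)$ is pulled back
from~$M$. So there is a closed $1$-form $\beta$ on $M$ for which
$$\alpha(t)-\alpha(0)=\int_0^t\beta_ay^a\,ds+O(1)$$
along every orbit. By Birkhoff's theorem, $\lim\alpha(t)/t$ exists almost
everywhere and has integral $\int\beta_ay^a\,d\nu=0$. This limit is
non-negative, so it vanishes almost everywhere. But suppose $\alpha$ vanished
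at some point. There would then be a non-empty open set, every orbit from which
makes a crossing within unit time. A set of orbits of positive measure would
spend a positive proportion of time in this open set, and for these the limit
would be positive. This is a contradiction.

The two lines thus have the form $j'=r^\pm j$, where the functions $r^\pm$ are
continuous on $\Sigma$ and satisfy
$$Xr^\pm+(r^\pm)^2+\Rho(y,y)=0.$$
Let $\tau=|r^+-r^-|^{-1/2}$. Then $X\tau=\frac12(r^++r^-)\tau$ and
$$X^2\tau+\Rho(y,y)\tau=-\tfrac14(r^+-r^-)^2\tau<0.$$
Convolving along the flow with a smooth approximate identity changes $\tau$,
$X\tau$, and $X^2\tau$ by uniformly small amounts. With the kernel fixed, the
same is true if we replace $\tau$ inside the convolution by a sufficiently
close smooth function. We may therefore suppose that $\tau$ is smooth and
positive with $X^2\tau+\Rho(y,y)\tau<0$. Adding $\tau(-y)$, we may suppose it
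is even. Take $\phi=-\log\tau$.
\end{proof}

\section{The twistor space}
We use the complex surface attached to a projective surface
in~\cite{or,lm}. Its relevance to transport equations has been developed
in~\cite{bp,blp}. The point of this section is that (\ref{convex}) is a
positivity condition at its boundary.

For $y\in\C\otimes TM$, put
$\Delta(y)=\epsilon(\operatorname{Re}y,\operatorname{Im}y)$, and let $W$ be the
open set where $\Delta>0$. The horizontal derivative acts on functions on~$W$,
and $\nabla_a\Delta=0$. Now $X=y^a\nabla_a$ is a complex vector field, with
conjugate $\bar X=\bar y^a\nabla_a$. The fields $X$ and
$\partial/\partial\bar y^a$ span an involutive distribution. It is
complementary to its conjugate because $y$ and $\bar y$ are independent. By the
Newlander--Nirenberg theorem, they are the $(0,1)$-vectors of a complex
structure on~$W$.

The quotient $Z=W/\C^*$ is a complex surface and an open disc bundle
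$\pi:Z\to M$. Its closure $\bar Z$ in ${\mathbb{P}}(\C\otimes TM)$ is a closed
disc bundle with boundary ${\mathbb{P}}(TM)$. The complex structure degenerates
along this boundary. Functions on $W$ with $f(\lambda y)=\lambda^kf(y)$ for
$\lambda\in\C^*$ are the sections of a holomorphic line bundle $\cO(k)$ on~$Z$,
which extends smoothly to~$\bar Z$. A Hermitian metric on the tautological
bundle $\cO(-1)$ is a positive function $h$ on $W$ with
$h(\lambda y)=|\lambda|^2h(y)$. Its curvature is
$-i\partial\bar\partial\log h$.

Near the boundary we use oriented unimodular bases of~$TM$, drawn from a
compact family, in which the point under consideration is represented by
$y=(1,t)$ with $|t|\leq1$. Then
$$\delta=\operatorname{Im}t=\Delta(y)$$
is comparable to the distance from the boundary in~$\bar Z$. The vectors
$\bar X$ and $T=2\delta\,\partial/\partial t$ form a basis of~$T^{1,0}Z$. We
call a real $(1,1)$-form \emph{standard} if, near the boundary, its matrix in
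this basis lies between two positive multiples of the identity. The volume form
of a standard metric is comparable to $\delta^{-3}$ times a smooth volume form
on~$\bar Z$, since $\operatorname{Im}X=\delta\nabla_2$.

The function $\phi$ of Proposition~\ref{riccati} lives on the boundary
of~$\bar Z$. Extend it arbitrarily to a smooth real function on~$\bar Z$.

\begin{proposition}\label{levi}
The curvature of the metric $h_\infty=\Delta e^{-\phi}$ on $\cO(-1)$ is
standard.
\end{proposition}
\begin{proof}
For vector fields $A$ of type $(1,0)$ and $B$ of type $(0,1)$, we have
\begin{equation}\label{ddbar}
\partial\bar\partial f(A,B)=ABf-[A,B]^{0,1}f.
\end{equation}
We compute on~$W$, in coordinates whose Christoffel symbols vanish at the base
point. There,
\begin{equation}\label{mixed}
[\partial/\partial y^2,X]=\nabla_2=\frac{X-\bar X}{2i\delta}.
\end{equation}
By~(\ref{curvature}), the commutator $[\bar X,X]$ is vertical, with
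$$[\bar X,X]^{0,1}=
\big(\Rho(\bar y,\bar y)y^c-\Rho(y,\bar y)\bar y^c\big)
\frac{\partial}{\partial\bar y^c}.$$
Its coefficients are $O(\delta)$. Also
$y^c\,\partial\Delta/\partial\bar y^c=0$ and
$\bar y^c\,\partial\Delta/\partial\bar y^c=\Delta$. In the basis $\bar X,T$,
the Levi forms of $-\log\Delta$ and $\phi$ are therefore
$$\begin{pmatrix}-\Rho(y,\bar y)&0\\ 0&1\end{pmatrix}\quad\mbox{and}\quad
\begin{pmatrix}X^2\phi&-iX\phi\\ iX\phi&0\end{pmatrix}+O(\delta),$$
where $X\phi$ and $X^2\phi$ are evaluated at the real vector
$(1,\operatorname{Re}t)$. At the boundary, the sum has lower right entry $1$
and its determinant is the left-hand side of~(\ref{convex}). The result follows
by compactness.
\end{proof}

\begin{proposition}\label{curves}
The bundle $\cO(-1)$ has positive degree on each compact irreducible complex
curve $C\subset Z$.
\end{proposition}
\begin{proof}
If $A=a\bar X+b\,\partial/\partial t$, then
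$-i\pi^*\epsilon(A,\bar A)=2|a|^2\Delta\geq0$. The fibres of $\pi$ are discs,
so $C$ is not contained in a fibre. Hence $\pi:C\to M$ has degree $d>0$. The
map $y\mapsto\operatorname{Re}y$ is an isomorphism of real bundles
$\cO(-1)\to\pi^*TM$. It reverses orientation, since it sends $(y,iy)$ to
$(\operatorname{Re}y,-\operatorname{Im}y)$. The degree in question is therefore
$-d\chi(M)>0$.
\end{proof}

\section{Holomorphic extension}
We shall extend $u$ holomorphically over~$Z$, in the manner of Hartogs. Two
standard results will be used.
\begin{itemize}
\item (Grauert~\cite{gra}.) Suppose a complex manifold has a smooth exhaustion
function that is strictly plurisubharmonic outside a compact set. Then it
contains a compact analytic set~$E$, without isolated points, such that global
holomorphic functions give local coordinates at every point outside~$E$.
\item (Andreotti--Vesentini; see \cite[Chapter VIII, \S4]{d}.) Let $\omega$ be
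a complete K\"ahler metric on a complex surface. Let $L$ be a Hermitian
holomorphic line bundle with curvature $-c\omega$, where $c>0$ is constant.
Then every $\bar\partial$-closed square-integrable $L$-valued $(0,1)$-form is
$\bar\partial$ of a square-integrable section.
\end{itemize}

Being even and homogeneous of degree two, $u$ is a section of $\cO(2)$ over the
boundary of~$\bar Z$. By Borel's lemma and a partition of unity, it extends to
a smooth section $\tilde u$ over $\bar Z$ such that
$\partial\tilde u/\partial\bar t$ vanishes to infinite order at the boundary.
The commutator $[\partial/\partial\bar y^a,X]$ is a combination of the fields
$\partial/\partial\bar y^b$. So $\partial(X\tilde u)/\partial\bar t$ also
vanishes to infinite order. But $X\tilde u=Xu=0$ on the boundary, and it
follows by induction that all derivatives of $X\tilde u$ vanish there. Thus,
\begin{equation}\label{flat}
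X\tilde u\mbox{ and }\partial\tilde u/\partial\bar t
\mbox{ vanish to infinite order at the boundary.}
\end{equation}

\begin{proposition}\label{kaehler}
There is a metric $h$ on $\cO(-1)$ whose curvature $\omega$ is a complete
K\"ahler metric on~$Z$. It may be chosen so that $\omega$ is standard and $h$
is comparable to $\delta^N$ near the boundary, for some $N\geq1$.
\end{proposition}
\begin{proof}
Since $u>0$, we may choose a smooth function $\Phi$ on $Z$ with
$$\Phi=\log|\tilde u|-\log h_\infty=-\log\delta+O(1)$$
near the boundary. By (\ref{ddbar}), (\ref{mixed}), and~(\ref{flat}), the Levi
form of $\log|\tilde u|$ in the basis $\bar X,T$ vanishes to infinite order at
the boundary. Proposition~\ref{levi} then shows that
$i\partial\bar\partial\Phi$ is standard. Moreover, $\bar X\Phi$ and $T\Phi$ are
bounded and $\Phi$ is an exhaustion. Hence every standard Hermitian metric on
$Z$ is complete.

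Grauert's theorem now provides a compact reduced curve~$E$, possibly empty. We
first find a metric with positive curvature near~$E$, by a familiar patching
argument. By Proposition~\ref{curves}, $\cO(-1)$ is ample on~$E$. So some
sections $s_j$ of a power $\cO(-k)|_E$ embed $E$ in projective space. Extend
them holomorphically to small open sets in~$Z$, and patch the extensions with a
partition of unity. Near~$E$, this gives a metric $(\sum|s_j|^2)^{-1/k}$
on~$\cO(-1)$. Locally, its logarithm differs from the one given by holomorphic
extensions by a term $\operatorname{Re}(af)$, where $a$ is smooth and $f$ is a
holomorphic defining function for~$E$. The Levi form of this term vanishes on
the Zariski tangent spaces of~$E$, so the curvature is positive on these
spaces. Next, let $\theta=\sum\chi_i|f_i|^2$, where the $f_i$ are local
defining functions and the $\chi_i$ form a subordinate partition of unity.
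Along~$E$, the Levi form of $\theta$ is non-negative, and its kernel is the
Zariski tangent space. By compactness, multiplying our metric by $e^{-C\theta}$
for large $C$ makes the curvature positive along~$E$.

There is therefore a metric $h_0$ on $\cO(-1)$ that has positive curvature on a
neighbourhood $U$ of $E$ and agrees with $h_\infty$ near the boundary. Choose
$b$ so that, wherever $\Phi\geq b$, both $i\partial\bar\partial\Phi$ and the
curvature of $h_0$ are positive. Let $K=\{\Phi\leq b+1\}$. By Grauert's
theorem, a finite sum $\psi$ of squared moduli of holomorphic functions is
strictly plurisubharmonic on the compact set $K\setminus U$. Let $\zeta$ be a
smooth function of compact support, equal to $1$ near~$K$. Let
$\kappa:\R\to\R$ be smooth and convex, with $\kappa=0$ on $(-\infty,b]$ and
$\kappa'=1$ on $[b+1,\infty)$. Put
$$h=h_0\exp\big(-C_1\zeta\psi-C_2\kappa(\Phi)\big).$$
For large $C_1$ and any $C_2\geq0$, the curvature is positive on~$K$. For large
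$C_2$ it is positive outside $K$ as well. It is standard, and $h$ is comparable
to $\delta^{1+C_2}$.
\end{proof}

\begin{theorem}\label{quadratic}
On a closed surface with Anosov geodesic flow, every solution $u$
of~{\rm(\ref{integral})} is a quadratic form in~$y$.
\end{theorem}
\begin{proof}
Give $\cO(2)$ the metric $h^{-2}$, whose curvature is $-2\omega$. This metric
and the volume form of $\omega$ grow only as powers of~$1/\delta$.
By~(\ref{flat}), the form $\bar\partial\tilde u$ is therefore
square-integrable. Hence $\bar\partial\tilde u=\bar\partial w$ for a
square-integrable section~$w$, and $\tilde u-w$ is holomorphic.

Identify a fibre of $Z$ with the unit disc by
$z=(y^1+iy^2)/(y^1-iy^2)$, and trivialise $\cO(2)$ there by $(y^1-iy^2)^2$. By
Fubini's theorem, $|w|^2/(1-|z|)$ is integrable over almost every fibre. On
such a fibre, $w$ tends to zero in $L^2$ along a sequence of circles
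$|z|=r_j$ with $r_j\to1$. The boundary values of $\tilde u$ are thus a limit of
holomorphic functions, so they have no negative Fourier modes. At
$z=e^{2i\vartheta}$, these boundary values are
$$e^{2i\vartheta}u(\cos\vartheta,\sin\vartheta).$$
Therefore $u(\cos\vartheta,\sin\vartheta)$ involves only the modes
$e^{2ik\vartheta}$ with $k\geq-1$. Since $u$ is real, only $k=-1,0,1$ occur. So
$u$ is quadratic on almost every tangent plane and, by continuity, on all of
them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surfaces}]
Clearly (1) implies~(2). A Finsler geodesic flow preserves its Liouville
volume, so (2) implies~(3). Given~(3), Proposition~\ref{volume} confines each
orbit of $X$ to a compact level set of~$u$, and (4) follows. If a closed
geodesic has multiplier $\lambda\neq1$, then the times taken by its successive
circuits form a geometric progression. It is then incomplete in one direction,
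so (4) implies~(5).

Given~(5), Proposition~\ref{livsic} and Theorem~\ref{quadratic} provide a
positive definite tensor $u_{ab}$ with $y^ay^by^c\nabla_au_{bc}=0$ for all~$y$.
Put $\sigma^{ab}=\epsilon^{ac}\epsilon^{bd}u_{cd}$. For $\xi\neq0$, the vector
$y^c=\xi_a\epsilon^{ac}$ spans the kernel of~$\xi$, and
$$y^a\xi_b\xi_c\nabla_a\sigma^{bc}=y^ay^by^c\nabla_au_{bc}=0.$$
This is~(\ref{hyperplanes}), and so (1) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finsler} and Corollary~\ref{douglas}]
A volume-preserving Anosov flow on a closed connected manifold has a dense
orbit. Hence metrisability follows from Theorem~\ref{higher} if $n\geq3$ and
from Theorem~\ref{surfaces} if $n=2$. The remaining assertions are
Proposition~\ref{unique}. The corollary follows because, on a closed manifold,
negative flag curvature makes the geodesic flow Anosov~\cite{f}.
\end{proof}

\section{Concluding remarks}
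The orientation of $M$ is only a convenience. Otherwise, we may pass to the
oriented double cover, where Proposition~\ref{unique} forces the deck
involution to preserve the metric.

It is pointed out in~\cite{em} that the metrisability operator and the Killing
operator $u_{ab}\mapsto\nabla_{(a}u_{bc)}$ coincide on surfaces but differ when
$n\geq3$. This accounts for the difference between our two theorems. Let $g$ be
a negatively curved metric on a closed manifold with $n\geq3$. Add to its
Levi-Civita connection a small non-zero tensor $\Gamma_{ab}{}^c$ that is
symmetric in $a,b$ and totally trace-free, with $\Gamma_{(abc)}=0$. The
resulting connection is special and Anosov, and it conserves $g_{ab}y^ay^b$. So
it satisfies conditions (3), (4), and (5) of Theorem~\ref{surfaces}. Suppose it
were metrisable by~$\hat g$. The Liouville volume of $\hat g$ would give a
solution of (\ref{integral}) conformal to~$\hat g$. By transitivity, $\hat g$
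would be conformal to~$g$, and $\Gamma$ would be a sum of trace terms. This is
impossible. Therefore, of the conditions in Theorem~\ref{surfaces}, only (2)
remains equivalent to metrisability in higher dimensions.

We have not found a criterion in terms of closed geodesics alone for $n\geq3$.
A natural candidate is that parallel transport on $y^\perp$ around closed
geodesics be uniformly bounded. Nor does our method decide whether, for
$n\geq3$, the dense orbit in Theorem~\ref{higher} can be dispensed with.

\end{document}
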